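\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}

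\begin{document}

\title[The motive of $B\PGL_n$]{Centralizers and the motive of the classifying space of $\PGL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classifying space of the complex group $\PGL_n$ is mixed Tate if and only if $n$ is divisible neither by $8$ nor by the square of an odd prime. The same condition characterizes the Chow K\"unneth property and the independence of the Chow ring from the ground field, see Theorem \ref{tMain} and Corollary \ref{cIntegral}. For instance, the Chow ring of $B\PGL_9$ modulo $3$ is not noetherian over a suitable extension field of $\CC$. As an application we determine which moduli stacks of quiver representations are mixed Tate.
\end{abstract}

\maketitle

\section{Introduction}\label{sIntroduction}

Let $G$ be a linear algebraic group over $\CC$. Its Chow ring $\CH^*(BG)$ is defined in \cite{Tot99} by
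\[
\CH^i(BG)=\CH^i(V^{\circ}/G),
\]
where $V^{\circ}$ is an open subset of a representation of $G$ on which the action is free and whose complement has codimension greater than $i$. Totaro \cite{Tot16} attached to $BG$ a motive $M^c(BG)$ in Voevodsky's category and asked when it is mixed Tate. If it is, then $BG$ has the \emph{Chow K\"unneth property}: the map $\CH^*(BG)\otimes\CH_*(Y)\to\CH_*(BG\times Y)$ is bijective for every separated scheme $Y$ of finite type. This in turn implies the \emph{weak Chow K\"unneth property}: the map $\CH^*(BG)\to\CH^*(BG_E)$ is surjective for every field $E\supset\CC$.

\

Our aim is to decide, for every $n$, whether $B\PGL_n$ has these properties. The answer is that each of the three holds exactly when $n$ is divisible neither by $8$ nor by the square of an odd prime. Earlier work gave positive answers for symmetric groups and other finite groups \cite{Tot16}, \cite{Pad}, and for the split linear, orthogonal and symplectic groups and $G_2$ \cite{Sella}. The group $\PGL_n$ is much less understood than the other classical groups, see \cite{M-V}. Its Chow ring was studied by Vezzosi \cite{Vez} for $n=3$ and by Vistoli \cite{Vis} for $n$ prime, and Gu \cite{Gu} described a subring for general $n$. Bergh \cite{Bergh} computed the class of $B\PGL_n$ in the Grothendieck ring of stacks for $n\le3$. In the other direction, Totaro \cite{Tot16} showed that nontrivial unramified cohomology of $V^{\circ}/G$ rules out the weak Chow K\"unneth property, which gives counterexamples among finite $p$-groups.

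We use no information on the unramified cohomology of $\PGL_n$, and we make no claim about the stable rationality of its linear quotients. Instead we pass to a centralizer in $\PGL_n$ and from there to a finite $p$-group. If $p^3$ divides $n$, this group can be chosen to have an unramified Brauer class. To reach the sharp bound $p^2$ for odd $p$ we need a different obstruction, which comes from functions on commuting pairs that are not commutators in any central extension.

\

The paper is arranged as follows. In Section \ref{sCentralizers} we show that the weak Chow K\"unneth property modulo $p$ is inherited by centralizers of elementary abelian $p$-subgroups. The obstruction is Theorem \ref{tRealization} in Section \ref{sPairs}, and in Section \ref{sWreath} we evaluate it on central quotients of wreath products. Section \ref{sMotive} treats the remaining values of $n$ by stratification and ends with the main result, Theorem \ref{tMain}, and its Corollary \ref{cIntegral}. Section \ref{sQuivers} contains the application to quivers.

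\section{Chow groups of centralizers}\label{sCentralizers}

We work over $\CC$, fix a prime $p$, and put $\Ch=\CH/p$. All stacks are quotient stacks, with Chow groups as in \cite{E-G}. A projective bundle or a flag bundle is always the one associated with a vector bundle of positive rank.

\begin{definition}\label{dConstant}
For a smooth stack $\cX$ and a field $E\supset\CC$ let
\[
C_E(\cX)=\mathrm{coker}\bigl(\Ch^*(\cX)\to\Ch^*(\cX_E)\bigr).
\]
We call $\cX$ \emph{$p$-constant} if $C_E(\cX)=0$ for all finitely generated $E/\CC$. A group $G$ is $p$-constant if $BG$ is.
\end{definition}

This is the weak Chow K\"unneth property with coefficients in $\FF_p$. It passes to open substacks, by the localization sequence. An affine bundle, a projective bundle or a flag bundle over $\cX$ is $p$-constant if and only if $\cX$ is.

The proof of the next result adapts Duflot's construction of non-zero-divisors in equivariant cohomology \cite{Duf}. A related description of the Chow rings of centralizers, in terms of Lannes's $T$-functor, is due to Hemminger \cite{Hem}.

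\begin{proposition}\label{pCentralizer}
Let $G$ be $p$-constant and let $A\subset G$ be an elementary abelian $p$-subgroup. Then the centralizer $Z=Z_G(A)$ is $p$-constant.
\end{proposition}

\begin{proof}
Embed $G$ in some $\GL_l$ so that $A$ lies in the diagonal torus $T$. Let $L$ be the centralizer of $A$ in $\GL_l$; it is a product of general linear groups. The smooth variety $M=G\backslash\GL_l$ carries a right action of $\GL_l$. The stack
\[
\cM=[M/T]=[G\backslash(\GL_l/T)]
\]
is an iterated affine bundle over a flag bundle over $BG$, so it is $p$-constant.

The fixed locus $M^A$ is smooth and closed. For $m\in M^A$ the orbit map $\GL_l\to M$ is smooth, and it is equivariant when $A$ acts on $\GL_l$ by conjugation. Taking invariants in tangent spaces, we see that the $L$-orbit of $m$ is open in $M^A$. Hence all these orbits are also closed. Let $F=Z\backslash L$ be the orbit of the base point. Then
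\[
\cF=[F/T]=[Z\backslash(L/T)]
\]
is obtained from $BZ$ by forming flag bundles and affine bundles, and it suffices to prove that $C_E(\cF)=0$. Let $e\in\Ch^*(\cF)$ be the top Chern class of the normal bundle $\nu$ of the closed embedding $i:\cF\to\cM$. We show:
\begin{itemize}
\item[(a)] multiplication by $e$ is zero on $C_E(\cF)$;
\item[(b)] multiplication by $e$ is injective on $C_E(\cF)$.
\end{itemize}

For (a), let $x\in\Ch^*(\cF_E)$. The class $i_*x$ is defined over $\CC$ because $\cM$ is $p$-constant. Hence so is $ex=i^*i_*x$.

For (b), note that $A$ acts trivially on $F$. The multiplication $T\times A\to T$ therefore induces a morphism $\mu:\cF\times BA\to\cF$ which restricts to the identity on $\cF$. Over any field containing $\CC$ we have $\Ch^*(\cF\times BA)=\Ch^*(\cF)[y_1,\dots,y_r]$, where the $y_i$ are the first Chern classes of a basis of the characters of $A$. This holds because $B\mu_p$ is the complement of the zero section in the $p$-th power of the universal line bundle on $B\Gm$. We obtain a split injection
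\[
\mu^*:C_E(\cF)\to C_E(\cF)\otimes\FF_p[y_1,\dots,y_r]
\]
with $\mu^*(ex)=\mu^*(e)\mu^*(x)$. Decompose $\nu=\bigoplus_{\chi}\nu_{\chi}$ according to the characters of $A$. The trivial character does not occur, since $F$ is open in $M^A$. Thus the part of $\mu^*(e)$ of highest degree in the $y_i$ is the nonzero polynomial
\[
\prod_{\chi\ne1}c_1(\chi)^{\mathrm{rk}\,\nu_{\chi}}\in\FF_p[y_1,\dots,y_r].
\]
Comparing terms of highest degree in the $y_i$, we see that multiplication by $\mu^*(e)$ is injective on $C_E(\cF)\otimes\FF_p[y_1,\dots,y_r]$. This proves (b).
\end{proof}

We shall test $p$-constancy by means of the following version of the decomposition of the diagonal, compare \cite{Tot16}, Sections 2 and 4. Cohomology is taken in the classical topology.

\begin{lemma}\label{lDiagonal}
Let $X$ be a smooth projective variety and $U\subset X$ the complement of a simple normal crossing divisor with components $D_i$. If $U$ is $p$-constant, then the Gysin map
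\[
\bigoplus_iH^1(D_i,\FF_p)\to H^3(X,\FF_p)
\]
is surjective.
\end{lemma}

\begin{proof}
For every scheme $Y$ of finite type the map $\Ch_*(Y)\otimes\Ch_*(U)\to\Ch_*(Y\times U)$ is onto. Indeed, over the generic point of a component of $Y$ any class agrees with one coming from $U$. After subtracting a product class we may therefore assume that it lies over a proper closed subset of $Y$, and we conclude by noetherian induction.

Take $Y=X$ and write $\iota_i:D_i\to X$ for the inclusions. By the localization sequence, the class of the diagonal in $\Ch_*(X\times X)$ has the form
\[
\sum_ka_k\times b_k+\sum_i(\mathrm{id}\times\iota_i)_*\gamma_i,\qquad\gamma_i\in\Ch_*(X\times D_i).
\]
Apply this correspondence to a class $w\in H^3(X,\FF_p)$. The products $a_k\times b_k$ annihilate classes of odd degree. So $w=\sum_i\iota_{i*}(\gamma_{i*}w)$ with $\gamma_{i*}w\in H^1(D_i,\FF_p)$.
\end{proof}

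\section{Functions on commuting pairs}\label{sPairs}

\begin{definition}\label{dPairing}
A \emph{pairing} on a finite group $\Gamma$ is a function $f$ from the set of commuting pairs of elements of $\Gamma$ to $\FF_p$ such that
\begin{itemize}
\item[(1)] $f(gxg^{-1},gyg^{-1})=f(x,y)$ for all $g\in\Gamma$;
\item[(2)] $f(x,x)=0$ and $f(y,x)=-f(x,y)$;
\item[(3)] for every $x$, the map $f(x,\cdot):Z_{\Gamma}(x)\to\FF_p$ is a homomorphism.
\end{itemize}
The pairing is \emph{realizable} if there is a central extension of $\Gamma$ by $\FF_p$ in which the commutator of lifts of $x$ and $y$ is $f(x,y)$, for all commuting $x$ and $y$.
\end{definition}

Every central extension by $\FF_p$ defines a pairing in this way. Conditions of this kind are familiar from discrete torsion in orbifold theories \cite{Vafa}. Bogomolov's theorem \cite{Bogo} describes the unramified Brauer group of $V^{\circ}/\Gamma$ as the group of classes in $H^2(\Gamma,\CC^*)$ whose commutators vanish on all commuting pairs. It thus concerns the kernel of the passage from extensions to commutators. We shall use the cokernel.

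\begin{theorem}\label{tRealization}
If a finite group $\Gamma$ is $p$-constant, then every pairing on $\Gamma$ is realizable.
\end{theorem}

\begin{proof}
Choose a representation $V$ of $\Gamma$ in which the complement of the free locus $V^{\circ}$ has codimension at least $3$. The variety $U=V^{\circ}/\Gamma$ is open in a vector bundle over $B\Gamma$, so it is $p$-constant. Moreover $\pi_1(U)=\Gamma$ and $H^2(U,\FF_p)=H^2(\Gamma,\FF_p)$. Let $j:U\to X$ be a smooth projective compactification with simple normal crossing boundary $\bigcup D_i$, and put $D_I=\bigcap_{i\in I}D_i$. The Leray spectral sequence of $j$ reads
\[
E_2^{a,b}=H^a(X,R^bj_*\FF_p)=\bigoplus_{|I|=b}H^a(D_I,\FF_p)\ \Longrightarrow\ H^{a+b}(U,\FF_p),
\]
and $d_2$ is the alternating sum of the Gysin maps.

If $\xi\in X$ lies on exactly $k$ boundary components, a small polydisc around $\xi$ meets $U$ in a space homotopy equivalent to a $k$-dimensional real torus. Let $\rho_{\xi}:\ZZ^k\to\Gamma$ be its monodromy, which is defined up to conjugation. The stalk of $R^2j_*\FF_p$ at $\xi$ is $H^2(\ZZ^k,\FF_p)$. Taking commutators identifies this group with the space of alternating bilinear forms on $\ZZ^k$.

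Now let $f$ be a pairing. By (1)--(3), $\rho_{\xi}^*f$ is a well-defined alternating bilinear form. These forms are compatible with passage to nearby points, so they define a section
\[
s\in H^0(X,R^2j_*\FF_p)=E_2^{0,2}.
\]
The theorem will follow from two assertions:
\begin{itemize}
\item[(a)] $s$ is the image of a class $\beta\in H^2(U,\FF_p)$;
\item[(b)] every commuting pair of $\Gamma$ is conjugate to a pair in the image of some $\rho_{\xi}$.
\end{itemize}
Indeed, by (a) the commutators in the central extension with class $\beta$ agree with $f$ on the image of each $\rho_{\xi}$. By (b) they then agree with $f$ everywhere.

\

\textbf{Proof of (a).} Fix $i$, and let $P$ run through the connected components of the intersections $D_i\cap D_{i'}$ with $i'\ne i$. Let $f_P$ be the value of $f$ on the ordered pair of monodromies around $D_i$ and $D_{i'}$ at a point of $P$. Up to an overall sign, the component of $d_2s$ in $H^2(D_i,\FF_p)$ is $\sum_Pf_P[P]$.

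Put $D_i^{\circ}=D_i\setminus\bigcup P$, and let $x_i\in\Gamma$ be the monodromy of a meridian of $D_i$. The meridian is central in the fundamental group of a punctured tubular neighbourhood of $D_i^{\circ}$, so this group maps to $Z_{\Gamma}(x_i)$. Composing with $f(x_i,\cdot)$ gives a homomorphism to $\FF_p$ by (3), and it kills the meridian by (2). We obtain a class in $H^1(D_i^{\circ},\FF_p)$ whose residue along $P$ is $f_P$. The Gysin sequence
\[
H^1(D_i^{\circ},\FF_p)\to\bigoplus_P\FF_p\to H^2(D_i,\FF_p)
\]
shows that $\sum_Pf_P[P]=0$. Hence $d_2s=0$.

The only other differential which can act on $s$ is $d_3$. Its target $E_3^{3,0}$ is the cokernel of $\bigoplus_iH^1(D_i,\FF_p)\to H^3(X,\FF_p)$, which is zero by Lemma \ref{lDiagonal}. So $s$ survives to $E_{\infty}^{0,2}$.

\

\textbf{Proof of (b).} A commuting pair $(x,y)$ is the monodromy of a $\Gamma$-torsor over $\Gm^2$. By Hilbert's Theorem 90 the twist of $V$ by this torsor is a vector space over $\CC(\Gm^2)$, so the twist of $V^{\circ}$ has a rational point. Thus the torsor is generically the pull-back of $V^{\circ}\to U$ along a rational map $\varphi:\Gm^2\dashrightarrow U$.

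Choose a sequence of point blow-ups $\Sigma\to\Aff^2$ such that $\varphi$ becomes a morphism $\Sigma\to X$, and such that the union $B$ of $\varphi^{-1}(X\setminus U)$ and the total transform of the axes is a normal crossing divisor. Call a node of the total transform of the axes \emph{good} if the meridians of its two branches form a basis of $\pi_1(\Gm^2)$. The origin is good. Blowing up a good node produces two good nodes, and blowing up another point does not affect it. So $\Sigma$ has a good node $\xi'$, and no third component of $B$ passes through $\xi'$.

On $\Sigma\setminus B$ the given torsor and the pull-back of $V^{\circ}\to U$ are isomorphic, because they are generically isomorphic. Their local monodromy group at $\xi'$ is $\langle x,y\rangle$. Since $\varphi$ maps a small bidisc around $\xi'$ into a small polydisc around $\xi=\varphi(\xi')$, this group is conjugate to a subgroup of the image of $\rho_{\xi}$.
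\end{proof}

\section{Central quotients of wreath products}\label{sWreath}

Let $\Delta$ be an elementary abelian group of order $q=p^r$. The wreath product $\mu_q\wr\Delta=\mu_q^{\Delta}\rtimes\Delta$ acts on $\CC[\Delta]$ by monomial matrices. We write
\[
\Gamma_{\Delta}=(\mu_q\wr\Delta)/\mu_q
\]
for its image in $\PGL_q$.

\begin{lemma}\label{lDescent}
Let $n=qm$, and assume $m\ne2$ if $p=2$. If $\PGL_n$ is $p$-constant, so is $\Gamma_{\Delta}$.
\end{lemma}

\begin{proof}
Choose a basis $e_{g,j}$ of $\CC^n$, with $g\in\Delta$ and $1\le j\le m$. Let $(\chi,t)\in\Hom(\Delta,\mu_p)\times\mu_p^m$ act on $e_{g,j}$ by $\chi(g)t_j$, and let $A$ be the image of this group in $\PGL_n$. The basis vectors have the distinct weights $(g,\epsilon_j)\in\Delta\times\FF_p^m$, where $\epsilon_1,\dots,\epsilon_m$ is the standard basis. A matrix centralizes $A$ modulo scalars if and only if it permutes the weight lines by a translation of the weights. A nonzero translation of $\FF_p^m$ preserves $\{\epsilon_1,\dots,\epsilon_m\}$ only if $p=m=2$. So the centralizer of $A$ is $Z=T\rtimes\Delta$, where $T$ is the diagonal torus of $\PGL_n$. By Proposition \ref{pCentralizer} it is $p$-constant.

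Write $t_{g,j}$ for the diagonal entries. Let $W_1$ and $W_2$ be the representations of $Z$ with bases of $T$-eigenvectors, permuted by $\Delta$, of weights
\[
t_{g,j}/t_{g,1}\quad(g\in\Delta,\ j\ge2),\qquad\text{respectively}\qquad t_{g,1}^q\Big/\prod_{h\in\Delta}t_{h,1}\quad(g\in\Delta).
\]
The points of $W_1\times\PP(W_2)$ with all coordinates nonzero form one open $Z$-orbit. The point with all coordinates equal to $1$ is fixed by $\Delta$. It is fixed by $t\in T$ precisely when $t_{g,j}$ is independent of $j$ and $t_{g,1}^q$ is independent of $g$. Its stabilizer is therefore $\Gamma_{\Delta}$. Hence $B\Gamma_{\Delta}$ is open in a vector bundle over a projective bundle over $BZ$.
\end{proof}

\begin{proposition}\label{pWreath}
The group $\Gamma_{\Delta}$ is not $p$-constant in either of the following cases:
\begin{itemize}
\item[(a)] $r=2$ and $p$ is odd;
\item[(b)] $r\ge3$.
\end{itemize}
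\end{proposition}

\begin{proof}
Identify $\mu_q$ with $\ZZ/q$. For commuting $x,y\in\Gamma_{\Delta}$ let $\zeta(x,y)\in\ZZ/q$ be the commutator of their lifts to $\mu_q\wr\Delta$. If the images of $x$ and $y$ in $\Delta$ lie in a subgroup $\Delta'$, the lifts preserve $\CC[\Delta']$. Taking determinants on this subspace gives
\begin{equation}\label{eDet}
|\Delta'|\cdot\zeta(x,y)=0.
\end{equation}

\textbf{Case (a).} Fix a basis $a,b$ of $\Delta$. Let $d(x,y)\in\FF_p$ be the determinant of the images of $x$ and $y$ in this basis, and let $\varepsilon(x,y)\in\FF_p$ be the reduction of $\zeta(x,y)\in\ZZ/p^2$. Put
\[
f(x,y)=\begin{cases}\varepsilon(x,y)^2/d(x,y)&\text{if }d(x,y)\ne0,\\0&\text{if }d(x,y)=0.\end{cases}
\]
Conditions (1) and (2) of Definition \ref{dPairing} are clear. For fixed $x$, both $d(x,\cdot)$ and $\varepsilon(x,\cdot)$ are homomorphisms from the centralizer of $x$ to $\FF_p$. By \eqref{eDet} the second vanishes on the kernel of the first. So $\varepsilon(x,\cdot)=\lambda\,d(x,\cdot)$ for some $\lambda\in\FF_p$, and $f(x,\cdot)=\lambda^2d(x,\cdot)$ is a homomorphism. Thus $f$ is a pairing. By Theorem \ref{tRealization} it is enough to show that $f$ is not realizable.

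Write the base of the wreath product additively as the group ring $(\ZZ/p^2)[\Delta]$. The scalars are the multiples of $\eta=\sum_{g\in\Delta}g$. The augmentation of $\eta$ is $p^2=0$, and the augmentation ideal is generated by $1-b$ and $a-1$. So there are $u,v$ in the group ring with
\[
(1-b)u+(a-1)v=\eta.
\]
The left side is the commutator of $u\cdot a$ and $v\cdot b$. For $k\in\ZZ$, the images $x_k$ and $y_k$ of $(ku)\cdot a$ and $(kv)\cdot b$ in $\Gamma_{\Delta}$ therefore commute, and $\zeta(x_k,y_k)=k$. As $d(x_k,y_k)=1$, we get
\[
f(x_k,y_k)=k^2.
\]

Suppose that a central extension $\hat{\Gamma}$ realizes $f$. The kernel $\hat M$ of $\hat{\Gamma}\to\Delta$ is abelian, because $f$ vanishes on pairs from the abelian group $\ker(\Gamma_{\Delta}\to\Delta)$. So $\hat M$ is a $\Delta$-module containing $\FF_p$. Choose lifts $\hat u,\hat v\in\hat M$ of the images of $u,v$, and lifts $\hat a,\hat b\in\hat{\Gamma}$ of $a,b$. The commutator of $(k\hat u)\cdot\hat a$ and $(k\hat v)\cdot\hat b$ is
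\[
k\bigl((1-b)\hat u+(a-1)\hat v\bigr)+[\hat a,\hat b]\in\hat M.
\]
As a function of $k$ this has second difference $0$. The second difference of $k^2$ is $2$, which is nonzero in $\FF_p$. This is a contradiction.

\

\textbf{Case (b).} Let $\alpha\in H^2(\Gamma_{\Delta},\CC^*)$ be the class of the extension $\mu_q\wr\Delta$. We have $k\alpha=0$ if and only if the character $z\mapsto z^k$ of the scalar subgroup $\mu_q$ extends to $\mu_q\wr\Delta$. On $\mu_q^{\Delta}$, any character of the wreath product is a power of the product of the $q$ coordinates, so it is trivial on scalars. Hence $\alpha$ has order $q$, and $p^2\alpha\ne0$. By \eqref{eDet} the commutators of $p^2\alpha$ vanish on all commuting pairs. By \cite{Bogo}, $p^2\alpha$ is a nonzero unramified Brauer class of $p$-power order. So the unramified cohomology of $V^{\circ}/\Gamma_{\Delta}$ with $\FF_p$-coefficients is nonzero in degree $2$, and $\Gamma_{\Delta}$ is not $p$-constant by \cite{Tot16}, Corollary 3.1.
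\end{proof}

\begin{remark}
Unramified Brauer classes like the one in case (b) go back to the work of Barge \cite{Barge} and Saltman \cite{Salt} on multiplicative invariant fields. The argument in case (a) must fail for $p=2$, because $B\PGL_4$ will turn out to be mixed Tate.
\end{remark}

\section{The motive of $B\PGL_n$}\label{sMotive}

We call a stack $\cX$ \emph{$p$-Tate} if its motive $M^c(\cX)$ with coefficients in $\ZZ_{(p)}$ is mixed Tate, that is, lies in the localizing subcategory generated by the Tate objects. A group $G$ is $p$-Tate if $BG$ is. We use four rules.
\begin{itemize}
\item[(R1)] If two of $\cX$, a closed substack and its open complement are $p$-Tate, so is the third.
\item[(R2)] A vector bundle, a projective bundle or a principal $\GL_l$-bundle over $\cX$ is $p$-Tate if and only if $\cX$ is. Hence the same holds for a principal bundle under a torus, and for the complement of the zero section in a vector bundle of positive rank.
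\item[(R3)] A group is $p$-Tate if and only if its reductive quotient (the quotient by its unipotent radical) is.
\item[(R4)] Let $\pi:\cY\to\cX$ be finite \'etale of degree prime to $p$, or a smooth projective morphism of smooth stacks whose fibres have Euler characteristic prime to $p$. If $\cY$ is $p$-Tate, so is $\cX$.
\end{itemize}
For the first three see \cite{Tot16}, Section 8, and \cite{Sella}. In (R4) we may assume by (R2) that $\cX$ is a scheme. Pull-back, multiplication by the top Chern class of the relative tangent bundle, and push-forward compose to multiplication by the Euler characteristic, by the projection formula. So $M^c(\cX)$ is a direct summand of $M^c(\cY)$.

By (R2), diagonalizable groups are $p$-Tate, and so is the product of a $p$-Tate group with a diagonalizable one. By (R1) and (R2), the product of a $p$-Tate stack with the space $\Conf_k$ of $k$ distinct ordered points of $\Aff^1$ is $p$-Tate.

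\

For positive integers $n_1,\dots,n_k$ put
\[
L(n_1,\dots,n_k)=(\GL_{n_1}\times\dots\times\GL_{n_k})/\Gm.
\]
We first reduce these groups to projective linear groups by a Euclidean algorithm, in the spirit of Schofield's reduction for quiver moduli \cite{Scho}.

\begin{lemma}\label{lEuclid}
If $\PGL_d$ is $p$-Tate for every divisor $d$ of $\gcd(n_1,\dots,n_k)$, then $L(n_1,\dots,n_k)$ is $p$-Tate.
\end{lemma}

\begin{proof}
We argue by induction on $\sum n_i$ and may assume $k\ge2$. The orbits of the group on $\Hom(\CC^{n_1},\CC^{n_2})\setminus0$ are classified by the rank $j\ge1$. The stabilizer of a map of rank $j$ has reductive quotient $L(j,n_1-j,n_2-j,n_3,\dots,n_k)$, with zero entries omitted. The new entries have smaller sum, and their greatest common divisor divides the old one. So all these stabilizers are $p$-Tate, and (R1) and (R2) apply.
\end{proof}

For prime degree we follow the stratification used for Chow rings in \cite{Vez} and \cite{Vis}.

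\begin{proposition}\label{pPrime}
The group $\PGL_p$ is $p$-Tate.
\end{proposition}

\begin{proof}
Let $T$ be the diagonal torus of $G=\PGL_p$ and $C$ the group generated by the cyclic permutation of the basis. Let $T\rtimes C$ act on the projectivization of the span of the matrix units $E_{i,i+1}$, $i\in\ZZ/p$. There are finitely many orbits. The open one has stabilizer $\mu_p\times C$, and the others have stabilizers contained in $T$. So $T\rtimes C$ is $p$-Tate.

Stratify the space $\mathfrak t$ of diagonal $p\times p$ matrices by the coincidences among the entries. The scalars contribute $\Aff^1\times B(T\rtimes C)$ to $[\mathfrak t/(T\rtimes C)]$. The other strata outside the open stratum $\mathfrak t^{\circ}$ are permuted freely by $C$, and they contribute stacks $\Conf_k\times BT$. Hence $[\mathfrak t^{\circ}/(T\rtimes C)]$ is $p$-Tate. It is an \'etale cover of degree $(p-1)!$ of $[\mathfrak t^{\circ}/(T\rtimes S_p)]$, which is the quotient by $G$ of the set of matrices with $p$ distinct eigenvalues. This quotient is $p$-Tate by (R4).

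Next consider the nonscalar matrices with exactly $k<p$ eigenvalues, of multiplicities $n_1,\dots,n_k$. Ordering the eigenvalues accordingly gives an \'etale cover of degree dividing $k!$. Modulo $G$, this cover is stratified by the Jordan type into stacks $\Conf_k\times BK$. Here $K$ has reductive quotient $L(m_1,\dots,m_l)$, where the $m_i$ are the multiplicities of the distinct Jordan blocks. Their greatest common divisor divides $p$, and it is smaller than $p$ because the matrix is not scalar. So it equals $1$, and $K$ is $p$-Tate by Lemma \ref{lEuclid}.

By (R1) and (R4), the quotient by $G$ of the set of all nonscalar matrices is $p$-Tate. This set is $\Aff^1\times(\mathfrak{sl}_p\setminus0)$, so $G$ is $p$-Tate by (R2).
\end{proof}

For degree $4$ we need a lemma on monomial actions.

\begin{lemma}\label{lIndexTwo}
Let $G$ act on a torus $S$ by automorphisms of the variety $S$. Assume that $G$ has a diagonalizable subgroup $D$ of index at most $2$ which acts by translations. Then $[S/G]$ is $p$-Tate. In particular $G$ is $p$-Tate.
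\end{lemma}

\begin{proof}
If $G=D$, then $[S/D]$ is a principal $S$-bundle over $BD$. So let the index be $2$. For a character $\chi$ of $D$ let $V=\mathrm{Ind}_D^G\chi$, and let $S_{\chi}\subset V$ be the complement of the two axes. The stack $[(S\times(V\setminus0))/G]$ is the union of $[(S\times S_{\chi})/G]$ and a stack $[(S\times\Gm)/D]$. We may therefore replace $S$ by $S\times S_{\chi}$. After finitely many such steps $D$ acts freely. Dividing by $D$, we may assume that $G=\ZZ/2$.

Every $\ZZ/2$-lattice is a direct sum of trivial, sign and regular lattices. So if $S$ is not a point, we can write $S=S'\times S''$ equivariantly, where after rescaling the coordinates $S''$ is one of the following:
\begin{itemize}
\item[(i)] $\Gm$ with $x\mapsto\pm x$;
\item[(ii)] $\Gm$ with $x\mapsto1/x$;
\item[(iii)] $\Gm^2$ with $(x,y)\mapsto(y,x)$.
\end{itemize}
In case (i), $[S/G]$ is a principal $\Gm$-bundle over $[S'/G]$. In case (ii) it is obtained from a projective bundle over $[S'/G]$ by removing a copy of $S'$. In case (iii) it is obtained from a vector bundle by removing the zero section and a copy of $S'\times\Gm$. We conclude by induction on $\dim S$.
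\end{proof}

\begin{proposition}\label{pFour}
The group $\PGL_4$ is $2$-Tate.
\end{proposition}

\begin{proof}
Write $\CC^4=\CC^2\otimes\CC^2$, and let $\sigma$ and $\tau$ be anticommuting involutions of $\CC^2$. Let $V_1,V_2$ be the eigenspaces of $\tau\otimes1$, and let $H\subset\PGL_4$ be the stabilizer of the unordered pair $\{V_1,V_2\}$. It acts by conjugation on
\[
W=\Hom(V_1,V_2)\oplus\Hom(V_2,V_1).
\]
Let $W^{\circ}$ be the set of $z\in W$ such that $z^2|_{V_1}$ has two distinct nonzero eigenvalues. There are three steps:
\begin{itemize}
\item[(a)] if $H$ is $2$-Tate, so is $\PGL_4$;
\item[(b)] $H$ has finitely many orbits on $\PP(W)\setminus\PP(W^{\circ})$, all with $2$-Tate stabilizers;
\item[(c)] $[W^{\circ}/H]$ is $2$-Tate.
\end{itemize}
By (R1) and (R2), steps (b) and (c) show that $[\PP(W)/H]$, and hence $H$, is $2$-Tate.

\

\textbf{Step (a).} The group $\PGL_4=\mathrm{SO}_6/\{\pm1\}$ acts on the Grassmannian of planes in the quadratic space $\Lambda^2\CC^4$, whose Euler characteristic is $15$. There are three orbits, according to the rank of the form on the plane. In rank $0$ the stabilizer is parabolic with reductive quotient $L(1,2,1)$. In rank $1$ the reductive quotient is $(\Gm\times\mathrm O_3)/\{\pm1\}\simeq\Gm\times\PGL_2$. A plane of rank $2$ contains two isotropic lines, which correspond to complementary planes in $\CC^4$, so its stabilizer is conjugate to $H$. Now apply Lemma \ref{lEuclid}, Proposition \ref{pPrime} and (R4).

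\

\textbf{Step (b).} Regard a nonzero $z\in W\setminus W^{\circ}$ as a representation of the cyclic quiver with two vertices, of dimension $(2,2)$. The matrix $z^2$ has at most one nonzero eigenvalue, and we can make it $1$ by scaling. So there are finitely many orbits.

Suppose first that the indecomposable summands of $z$ are pairwise non-isomorphic. Then $\Aut(z)$ is connected and solvable. Let $K$ be the stabilizer of $[z]$ in the identity component $L(2,2)$ of $H$. If $z$ is nilpotent, all its nonzero multiples are conjugate to it, and $K$ is an extension of $\Gm$ by $\Aut(z)/\Gm$. Otherwise the only multiples conjugate to $z$ are $\pm z$, and $K$ is the product of $\Aut(z)/\Gm$ and the central subgroup $\langle\tau\otimes1\rangle$. In both cases the reductive quotient of $K$ is diagonalizable. As $K$ has index at most $2$ in the full stabilizer, (R3) and Lemma \ref{lIndexTwo} apply.

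Suppose next that a summand is repeated. If it had dimension $(1,0)$ or $(0,1)$, then $z$ would be zero. So $z$ is conjugate to a multiple of $z_0\otimes1$, where $z_0$ is $\sigma$ or a nonzero nilpotent matrix anticommuting with $\tau$. The stabilizer of $[z]$ is $\mu_2^2\times\PGL_2$ or $\Gm\times\PGL_2$ respectively, and both groups are $2$-Tate.

\

\textbf{Step (c).} Let $\mathfrak c\subset W$ be the plane of matrices $\sigma\otimes\mathrm{diag}(s_1,s_2)$. Every $H$-orbit in $W^{\circ}$ meets
\[
\mathfrak c^{\circ}=\mathfrak c\cap W^{\circ}=\{s_1s_2\ne0,\ s_1\ne\pm s_2\}.
\]
For $z\in\mathfrak c^{\circ}$ the plane $\mathfrak c$ is spanned by $z$ and $z^3$. Hence $[W^{\circ}/H]=[\mathfrak c^{\circ}/N]$, where $N$ is the stabilizer of $\mathfrak c$ in $H$.

Use the second tensor factor to write $\CC^4=\CC^2\oplus\CC^2$, and let $\pi$ exchange the two summands. The group $N$ normalizes the span of the products of two elements of $\mathfrak c$, so it permutes the summands. A block diagonal matrix $h_1\oplus h_2$ lies in $N$ if and only if each $h_i$ conjugates $\sigma$ to $\pm\sigma$ and $\tau$ to $\pm\tau$, the sign for $\tau$ being the same for both blocks. Thus $N$ is generated by $\pi$, the block matrix $\kappa=1\oplus\tau$, and the normal diagonalizable subgroup
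\[
D=\langle\,1\otimes\mathrm{diag}(t,1),\ \sigma\otimes1,\ \tau\otimes1\,\rangle\simeq\Gm\times\mu_2^2.
\]
The quotient $N/D=\langle\kappa,\pi\rangle$ is a Klein four-group.

Let $S_1=\{s_1s_2\ne0\}\subset\mathfrak c$. The set $S_1\setminus\mathfrak c^{\circ}$ consists of two punctured lines exchanged by $\kappa$, so its quotient by $N$ is covered by Lemma \ref{lIndexTwo}. It remains to treat $[S_1/N]$. Let $W'$ be the representation of $N$ spanned by the matrices
\[
1\otimes E_{12},\quad\tau\otimes E_{12},\quad1\otimes E_{21},\quad\tau\otimes E_{21},
\]
with coordinates $x_1,\dots,x_4$, and let $S_2=\{x_1x_2x_3x_4\ne0\}$. The group $D$ acts diagonally on $W'$, and $N/D$ permutes the four axes simply transitively. So the stabilizer of any coordinate stratum of $W'\setminus0$ other than $S_2$ contains $D$ with index at most $2$. By Lemma \ref{lIndexTwo}, (R1) and (R2), it suffices to treat $[(S_1\times S_2)/N]$.

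The three generators of $D$ multiply $(s_1,s_2;x_1,\dots,x_4)$ by
\[
(1,1;t,t,t^{-1},t^{-1}),\qquad(1,1;1,-1,1,-1),\qquad(-1,-1;1,1,1,1).
\]
So $D$ acts freely, and the quotient is the torus with coordinates
\[
u=s_1s_2,\quad v=\frac{s_1}{s_2},\quad a=x_1x_3,\quad b=x_2x_4,\quad w=\frac{x_1x_4}{x_2x_3}.
\]
On it we have
\[
\kappa(u,v,a,b,w)=(-u,-v,b,a,1/w),\qquad\pi(u,v,a,b,w)=(u,1/v,a,b,1/w).
\]
The factors with coordinates $u$, $w$ and $(a,b)$ can be discarded one after the other, as in cases (i), (ii) and (iii) of the proof of Lemma \ref{lIndexTwo}. The loci $w\in\{0,\infty\}$ and the punctured $a$- and $b$-axes now contribute quotients of tori by groups of order $2$, which are $2$-Tate by that lemma. We are left with the quotient of $\Gm$ by the group $v\mapsto\pm v^{\pm1}$. The invariant $v^2+v^{-2}$ stratifies it into $\Aff^1\setminus\{\pm2\}$ and two copies of $B\mu_2$, so it is $2$-Tate.
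\end{proof}

\begin{theorem}\label{tMain}
For a prime $p$ and an integer $n\ge1$ the following are equivalent:
\begin{itemize}
\item[(1)] $B\PGL_n$ is mixed Tate with coefficients in $\ZZ_{(p)}$;
\item[(2)] $B\PGL_n$ has the Chow K\"unneth property with coefficients in $\ZZ_{(p)}$;
\item[(3)] the map $\CH^*(B\PGL_n)/p\to\CH^*(B\PGL_{n,E})/p$ is surjective for every finitely generated field $E/\CC$;
\item[(4)] $p$ is odd and $p^2\nmid n$, or $p=2$ and $8\nmid n$.
\end{itemize}
\end{theorem}

\begin{proof}
The implications (1) $\Rightarrow$ (2) $\Rightarrow$ (3) hold for all groups \cite{Tot16}.

Suppose that (4) fails. If $p$ is odd, take $\Delta$ of order $p^2$. If $p=2$, take $\Delta$ of order equal to the largest power of $2$ dividing $n$. By Proposition \ref{pWreath} the group $\Gamma_{\Delta}$ is not $p$-constant. By Lemma \ref{lDescent} neither is $\PGL_n$, so (3) fails.

Finally assume (4), and let $q$ be the largest power of $p$ dividing $n$. By Propositions \ref{pPrime} and \ref{pFour}, $\PGL_d$ is $p$-Tate for every $d$ dividing $q$. We may thus assume $q<n$. Then $L(q,n-q)$ is $p$-Tate by Lemma \ref{lEuclid}, and hence so is the stabilizer $P\subset\PGL_n$ of a $q$-dimensional subspace. The fibres of $BP\to B\PGL_n$ are Grassmannians of Euler characteristic $\binom nq\equiv n/q\not\equiv0\pmod p$. So (1) follows from (R4).
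\end{proof}

\begin{corollary}\label{cIntegral}
With integer coefficients, each of the mixed Tate, Chow K\"unneth and weak Chow K\"unneth properties holds for $B\PGL_n$ if and only if $n$ is divisible neither by $8$ nor by the square of an odd prime.

If condition (4) of Theorem \ref{tMain} fails for $p$, there are a field $E\supset\CC$ and an integer $i$ such that $\CH^i(B\PGL_{n,E})/p$ is infinite. In particular the ring $\CH^*(B\PGL_{n,E})/p$ is not noetherian.
\end{corollary}

\begin{proof}
Each of the three properties implies (3), and hence (4), for all $p$. Conversely, suppose that $M=M^c(B\PGL_n)$ is mixed Tate after localization at every prime. The Tate objects are compact, so the Bousfield localization $Q$ which annihilates exactly the mixed Tate motives commutes with direct sums. Therefore $Q(M)\otimes\ZZ_{(p)}=Q(M\otimes\ZZ_{(p)})=0$ for all $p$. Testing against compact generators gives $Q(M)=0$. So $M$ is mixed Tate, and the other two properties follow.

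If (4) fails, then $\CH^i(U)/p\to\CH^i(U_E)/p$ is not surjective for some $i$, some $E$ and some approximation $U=V^{\circ}/\PGL_n$ which computes $\CH^i$. By \cite{Tot16}, Lemma 2.5, the group $\CH^i(U_E)/p$ is then infinite for a suitable choice of $E$.
\end{proof}

\section{Applications to representations of quivers}\label{sQuivers}

Consider a finite quiver and a dimension vector $(n_1,\dots,n_k)$ with positive entries. The group $L=L(n_1,\dots,n_k)$ acts on the vector space $R$ of representations of this dimension. The quotient $[R/L]$ is the moduli stack of representations, with the scalar automorphisms removed.

\begin{theorem}\label{tQuiver}
Let $g=\gcd(n_1,\dots,n_k)$. If $g$ is divisible neither by $8$ nor by the square of an odd prime, then $[R/L]$ is mixed Tate. Otherwise $[R/L]$ does not have the weak Chow K\"unneth property.
\end{theorem}

\begin{proof}
The stack is a vector bundle over $BL$, so we may replace it by $BL$. In the first case, Lemma \ref{lEuclid} and Theorem \ref{tMain} show that $L$ is $p$-Tate for all $p$. It is then mixed Tate, as in the proof of Corollary \ref{cIntegral}.

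Now suppose that $L$ is $p$-constant, with $k\ge2$ and $n_1\le n_2$. The injective maps form an open orbit in $\Hom(\CC^{n_1},\CC^{n_2})$, so its stabilizer is $p$-constant. Passing to the reductive quotient does not change Chow rings. Hence $L(n_1,n_2-n_1,n_3,\dots,n_k)$ is $p$-constant. Repeating this step, we find that $\PGL_g$ is $p$-constant, and Theorem \ref{tMain} applies.
\end{proof}

For example, the stack of pairs of $n\times n$ matrices modulo conjugation by $\PGL_n$ is mixed Tate for $n\le7$ and for $10\le n\le15$, and it is not mixed Tate for $n=8,9,16,18$.

\end{document}
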